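# Dimension-free Berry–Esseen bounds for permutation statistics and exchangeable pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bolthausen's Berry–Esseen theorem holds for vector-valued permutation statistics, over all convex sets and under arbitrary stratification, with an absolute constant. This proves a conjecture of Raič and removes its factor $d^{1/4}$. A fourth-moment version identifies $d=\sqrt n$ as the dimension threshold for normal approximation in randomized experiments. We also prove a convex-set bound with an absolute constant for arbitrary exchangeable pairs with bounded increments. It rests on a third result: in every dimension, the total variation distance to the Gaussian is at most seven times the Stein discrepancy.

## 1. Results

Throughout, $Z,G,G'$ are standard Gaussian vectors in $\mathbb R^d$, independent of each other and of everything else, and $\gamma$ is their law. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Hilbert–Schmidt norm and inner product. The letters $C,c$ denote positive absolute constants. The convex distance is
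$$d_c(X,Y)=\sup\{|P(X\in K)-P(Y\in K)|:\ K\subset\mathbb R^d\text{ convex and Borel}\},$$
and $d_{TV}$ is the same supremum over all Borel sets.

### 1.1 Permutation statistics

Partition $\{1,\dots,n\}$ into strata $I_1,\dots,I_\nu$ of sizes $n_k\ge2$. Let $\pi$ be uniform among the permutations that preserve each stratum. For $i,j$ in the same stratum let $a_{ij}\in\mathbb R^d$, with all row and column sums equal to zero. Put
$$W=\sum_i a_{i\pi(i)},\qquad \beta_p=\sum_k\frac1{n_k}\sum_{i,j\in I_k}|a_{ij}|^p,$$
and assume $\operatorname{Cov}W=I$. Every nondegenerate stratified linear permutation statistic can be standardized in this way.

The best previous bounds on $d_c(W,Z)$ were the following.

- For $d=1$, the bound $C\beta_3$ is due to Bolthausen [3] for one stratum, and to Tian, Yang and Ding [17] in general.
- For $d>1$ and one stratum, Bolthausen and Götze [4] obtained $C_d\beta_3$ with $C_d$ unspecified. Raič announced a constant of order $d^{1/4}$ in a 2015 talk. Wang and Li [18] record this as an unproved conjecture. For simple random sampling they prove a bound of the order of its cube root.
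- If all coordinates of all $a_{ij}$ are bounded by $B$, then [17, Theorem 4] gives a bound with leading term $Cd^{13/4}B(nB^2+\nu)$. It extends a result of Shi and Ding [16].

For independent summands, the factor $d^{1/4}$ in Bentkus's theorem [2] was recently removed by Ling [11] and Zhilova [19]. Zhilova also obtained sharp fourth-moment bounds.

**Theorem 1.** For $0<r\le1$ let $\varphi_r(x)=\min(x^2,x^3,x^4/r)$. Then
$$d_c(W,Z)\le C\Big(r+\sum_k\frac1{n_k}\sum_{i,j\in I_k}\varphi_r(|a_{ij}|)\Big).$$
In particular, letting $r\to0$ or taking $r=\min(1,\sqrt{\beta_4})$,
$$d_c(W,Z)\le C\min\big(\beta_3,\sqrt{\beta_4}\big).\tag{1}$$

The constant does not depend on the dimension, the number of strata or their sizes. Since $\beta_2\le d$, in the setting of [17, Theorem 4] we get the bound $CdB$.

### 1.2 Exchangeable pairs

The next theorem assumes no product or permutation structure.

**Theorem 2.** Let $(W,W')$ be any exchangeable pair in $\mathbb R^d$ such that $D=W'-W$ satisfies $|D|\le\varepsilon$. Given $\lambda>0$, define $R$ and $\Gamma$ by
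$$E[D\mid W]=-\lambda(W+R),\qquad \Gamma=\frac1{2\lambda}E[DD^T\mid W].$$
Then
$$d_c(W,Z)\le C\Big(E|R|+\big(E\|\Gamma-I\|^2\big)^{1/2}+\varepsilon\sqrt d\Big).$$

The general tool used in [16, 17] is the theorem of Fang and Röllin [8]. For such pairs, with $R=0$ and identity covariance, its leading term is $d^{11/4}\varepsilon$. Unbounded increments can be treated by setting $W'=W$ whenever $|D|>\varepsilon$, which preserves exchangeability.

### 1.3 Total variation

**Theorem 3.** Let $X,R$ be random vectors and $A$ a random matrix such that
$$E[X\cdot V(X)-\operatorname{div}V(X)]=E[R\cdot V(X)+\langle A,\nabla V(X)\rangle]\tag{2}$$
for all $V\in C_c^\infty(\mathbb R^d;\mathbb R^d)$. Then
$$d_{TV}(X,Z)\le 2E|R|+7\big(E\|A\|^2\big)^{1/2}.$$

When $R=0$, the matrix $I+A$ is a Stein kernel and $(E\|A\|^2)^{1/2}$ is the corresponding Stein discrepancy. The inequality is classical for $d=1$. For $d>1$, the discrepancy was known to control the Wasserstein distance [10], the convex distance up to a power of $d$ [13], and total variation under extra hypotheses with a logarithmic loss [12]. To our knowledge, Theorem 3 is new for every $d\ge2$.

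Combined with the estimate of Nourdin and Rosiński [14], it gives a dimension-free fourth moment theorem. Every vector $F$ of multiple Wiener–Itô integrals with identity covariance satisfies
$$d_{TV}(F,Z)\le 7\big(E|F|^4-d(d+2)\big)^{1/2}.$$

### 1.4 Tools and credit

The proof of Theorem 1 uses the following result. The proofs of Theorems 2 and 3 do not.

**Theorem Z** (Zhilova [19, Theorem 1.1]). If $\sum_i v_iv_i^T=I$ and $\eta_i$ are independent uniform signs, then $d_c(\sum_i\eta_iv_i,Z)\le 11(\sum_i|v_i|^4)^{1/2}$.

Zhilova applies this conditionally after random swaps, and Section 4 adapts that strategy to permutations. Section 3 uses Götze's recursive method [9], Gaussian smoothing of a pair as in Bonis [5], and the symmetry argument of Fang and Koike [7]. Section 2 replaces the Calderón–Zygmund decomposition by an obstacle problem. We recall this idea from work of Ouyang, Spector and Stockdale on dimension-free weak-type bounds for Riesz transforms (cited from memory), and we prove the version we need.

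We use three standard facts, in which $K$ is convex.

**(G1)** $P(0<\operatorname{dist}(Z,K)\le y)\le4d^{1/4}y$, and $\gamma(\partial K)=0$. This is Ball's theorem [1]; see also [15].

**(G2)** $d_{TV}(N(0,\Sigma_1),N(0,\Sigma_2))\le C\|\Sigma_2^{-1/2}\Sigma_1\Sigma_2^{-1/2}-I\|$. This follows from Pinsker's inequality.

**(G3)** The function $u=u_{K,\sigma}$ defined by $u(x)=P(x+\sigma G\in K)$ is log-concave, by Prékopa's theorem, and
$$|\nabla u|\le\sigma^{-1},\qquad \|\nabla^2u\|^2\le2\sigma^{-4}u(1-u).$$
The last bound is Cauchy–Schwarz applied to $\langle B,\nabla^2u(x)\rangle=\sigma^{-2}\operatorname{Cov}(1_K(x+\sigma G),G^TBG)$.

## 2. Proof of Theorem 3

Let $\mathcal L=\Delta-x\cdot\nabla$. Let $\nabla^*V=x\cdot V-\operatorname{div}V$ be the adjoint of $\nabla$ in $L^2(\gamma)$. In this section all integrals, $L^p$ norms and Sobolev spaces refer to $\gamma$. Recall that $\nabla^*$ maps $W^{k+1,2}$ boundedly into $W^{k,2}$, that the domain of $\mathcal L$ is $W^{2,2}$, and that $\|\nabla^2f\|_2\le\|\mathcal Lf\|_2$.

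Put $s=(E\|A\|^2)^{1/2}$ and assume that $s$ and $E|R|$ are finite.

**Step 1: regularization.** Let $0\le\chi\le1$ be smooth and compactly supported. Apply (2) to $\chi V$. This shows that (2) holds under the probability measure proportional to $\chi(X)\,dP$, with $R$ replaced by $R+(I+A)\nabla\chi(X)/\chi(X)$. As $\chi\to1$ and $\sup|\nabla\chi|\to0$, both sides of the desired inequality converge. So we may assume that $X$ is bounded.

Next, for $0<t<1$ the triple $(tX+\sqrt{1-t^2}\,G,\ tR,\ t^2A)$ satisfies (2), by Gaussian integration by parts. Total variation is lower semicontinuous under weak convergence, so it suffices to treat this triple, which we rename $(X,R,A)$.

The conditional density of the new $X$ with respect to $\gamma$, given the old triple, is uniformly bounded. Hence the density $p$ of $X$ with respect to $\gamma$ and the functions
$$b=p\,E[R\mid X=\cdot\,],\qquad F=p\,E[A\mid X=\cdot\,]$$
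are bounded. They satisfy $\|b\|_1\le E|R|$ and $\int\|F\|^2/p\le s^2$. By density, (2) extends to
$$\int p\,\nabla^*V=\int\big(b\cdot V+\langle F,\nabla V\rangle\big),\qquad V\in W^{1,2}.\tag{3}$$

Let $T=d_{TV}(X,Z)=\int(1-p)_+=\int(p-1)_+$. Write $F=F_1+F_2$ with $F_1=F1_{\{p\le2\}}$. Since $\int_{\{p>2\}}p\le2T$,
$$\|F_1\|_2\le\sqrt2\,s,\qquad a:=\|F_2\|_1\le s\sqrt{2T}.$$

**Step 2: an obstacle problem.** Fix $\ell>0$. On matrix-valued functions $U\in W^{1,2}$, the functional
$$\int\Big(\tfrac12\|\nabla U\|^2+\|U\|^2+\ell\|U\|-\langle F_2,U\rangle\Big)$$
is convex, continuous and coercive. Let $U$ be its minimizer and let $\Omega=\{U\ne0\}$. The Euler–Lagrange condition is
$$F_2=(2-\mathcal L)U+Q,\qquad \|Q\|\le\ell,\qquad Q=\ell U/\|U\|\ \text{ on }\Omega.\tag{4}$$
Since $F_2-Q\in L^2$, we have $U\in W^{2,2}$.

The gradient of a Sobolev function vanishes almost everywhere on its zero set. Applying this twice, $\nabla U$ and $\nabla^2U$ vanish almost everywhere off $\Omega$. Therefore
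$$Q=F_2\quad\text{and}\quad\nabla^*\nabla^*U=0\qquad\text{a.e. off }\Omega.\tag{5}$$

Test (4) against $U/(\|U\|^2+\eta)^{1/2}$. As a function of $U$ this is the gradient of a convex function, so $(2-\mathcal L)U$ contributes a nonnegative amount. Letting $\eta\downarrow0$ gives $\ell\gamma(\Omega)\le\int_\Omega\|F_2\|$. Together with (5), this yields
$$\gamma(\Omega)\le a/\ell,\qquad \|Q\|_1\le a,\qquad \|Q\|_2\le\sqrt{\ell a}.$$

**Step 3: Stein's equation off $\Omega$.** Let $h$ be the indicator of $\{p<1\}\setminus\Omega$. Let $f=\int_0^\infty(P_th-\int h)\,dt$, where $P_t$ is the Ornstein–Uhlenbeck semigroup. Then $-\mathcal Lf=h-\int h$, so $\|\nabla^2f\|_2\le1$. Mehler's formula gives
$$|\nabla f|\le\tfrac12\int_0^\infty e^{-t}(1-e^{-2t})^{-1/2}dt\le1.$$

The commutation relation $(2-\mathcal L)\nabla^2=\nabla^2(-\mathcal L)$ gives, first for polynomials and then for all $f\in W^{2,2}$,
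$$\int\langle(2-\mathcal L)U,\nabla^2f\rangle=\int(\nabla^*\nabla^*U)(-\mathcal Lf).$$
For our $f$ the right side is zero. Indeed, $h\,\nabla^*\nabla^*U=0$ by (5), and $\int\nabla^*\nabla^*U=0$.

Taking $V=\nabla f$ in (3), we obtain
$$\int(p-1)h=\int\big(b\cdot\nabla f+\langle F_1+Q,\nabla^2f\rangle\big).$$
Hence
$$T\le\gamma(\Omega)+\int(1-p)h\le \frac a\ell+\sqrt{\ell a}+E|R|+\sqrt2\,s.$$
Take $\ell=a^{1/3}$, or any $\ell$ if $a=0$. The first two terms then sum to
$$2a^{2/3}\le(16s^2T)^{1/3}\le(8s+T)/3.$$
Rearranging gives $T\le2E|R|+7s$. ∎

## 3. Proof of Theorem 2

For a noise level $\sigma>0$ we always write $\theta=\sigma d^{1/4}$ and $Y_\sigma=W+\sigma G$. Theorem 3 handles $\theta=1$. A recursive estimate lowers $\theta$ to the order of the desired bound, and a convexity argument removes the remaining noise.

### 3.1 Two Gaussian lemmas

**Lemma 4.** For convex $K$ and $\sigma>0$, we have $E\,|1_K(Z)-u_{K,\sigma}(Z)|^{1/2}\le C\theta$.

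*Proof.* Write $u_\sigma=u_{K,\sigma}$. A separating half-space gives $u_\sigma(x)\le\exp(-\operatorname{dist}(x,K)^2/2\sigma^2)$. By (G1), the event $Z\notin K$ therefore contributes at most $C\theta$.

In particular $P(Z\notin K,\ Z+\sigma G\in K)\le C\theta$. By (G2), $d_{TV}(Z,Z+\sigma G)\le C\min(1,\theta^2)\le C\theta$. Hence
$$E[1_K(Z)(1-u_\sigma(Z))]\le C\sigma d^{1/4}\qquad\text{for every }\sigma>0.\tag{6}$$

Suppose that $u_{m\sigma}(x)\ge0.9$ for an integer $m\ge1$. The convex set $K'=(K-x)/(m\sigma)$ has Gaussian measure greater than $\Phi(1)$, so it contains the unit ball $\mathbb B$. Thus $mK'\supset K'+(m-1)\mathbb B$, and Gaussian concentration gives $1-u_\sigma(x)\le e^{-(m-1)^2/2}$.

Classify $x\in K$ by the least $m$ with $u_{m\sigma}(x)<0.9$. If there is none, then $u_\sigma(x)=1$. By (6) and Markov's inequality, class $m$ has Gaussian measure at most $Cm\theta$. So the event $Z\in K$ contributes at most $\sum_m Cm\theta\, e^{-(m-2)_+^2/4}\le C\theta$. ∎

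**Lemma 5.** Let $K\neq\emptyset$ be convex and let $0<r\le1$. There is a smooth, convex, 1-Lipschitz function $g\ge0$ with bounded Hessian such that
$$g\le r\text{ on }K,\qquad x\cdot\nabla g\le g+2,\qquad \gamma(g\le y)\le\gamma(K)+Cy\sqrt d\quad(y>0).$$

*Proof.* Let $h$ be the support function of $K$. With the convention $\sup\emptyset=0$, put
$$g_0(x)=\sup_{|e|=1,\ h(e)<\infty}\frac{(e\cdot x-h(e))_+}{1+h(e)_+}.$$
This function is convex, 1-Lipschitz and zero on $K$. It satisfies $g_0(tx)\le tg_0(x)+t-1$ for $t\ge1$, so $x\cdot\nabla g_0\le g_0+1$ almost everywhere.

The convex set $K_y=\bigcup_{1\le t\le1+y}tK$ has support function $h+yh_+$. Hence $\{g_0\le y\}$ is the closure of $K_y+y\mathbb B$. On each ray from the origin, $K_y\setminus K$ lies in an interval of radii of the form $[b,(1+y)b]$. By (G2),
$$\gamma(K_y\setminus K)\le\sup_bP\big(b\le|Z|\le(1+y)b\big)\le Cy\sqrt d.$$
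With (G1), this gives $\gamma(g_0\le y)\le\gamma(K)+Cy\sqrt d$.

Let $g$ be the convolution of $g_0$ with a smooth symmetric probability density supported in $r\mathbb B$. Then $g_0\le g\le g_0+r$, and all the stated properties follow. ∎

### 3.2 A Stein identity for the smoothed vector

Let $\kappa$ be the sum of the three terms in Theorem 2. We may assume $\kappa\le1$. Enlarging $\varepsilon$ to $\kappa/\sqrt d$, we have
$$E|R|\le\kappa,\qquad E\|\Gamma-I\|^2\le\kappa^2,\qquad |D|\le\varepsilon=\kappa/\sqrt d.$$
Since $W+R$ is bounded, $E|W|<\infty$.

Let $V$ be a bounded smooth vector field with bounded derivative. Exchangeability gives $E[D\cdot(V(W+\sigma G)+V(W'+\sigma G))]=0$. Therefore
$$E[(W+R)\cdot V(Y_\sigma)]=\int_0^1\psi(t)\,dt,\qquad \psi(t)=\frac1{2\lambda}E\langle DD^T,\nabla V(Y_\sigma+tD)\rangle.\tag{7}$$
Under the expectation over $G$, shifting $Y_\sigma$ by $tD$ is the same as multiplying by
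$$\Lambda_\sigma(t)=\exp\Big(\frac{t\,D\cdot G}{\sigma}-\frac{t^2|D|^2}{2\sigma^2}\Big).$$

**Lemma 6.** For $\sigma\ge\varepsilon$ there is a random matrix $A_\sigma$ such that, for all $V$ as above,
$$E[(W+R)\cdot V(Y_\sigma)]=E\langle I+A_\sigma,\nabla V(Y_\sigma)\rangle,$$
and
$$E[\|A_\sigma\|^2\mid W]^{1/2}\le2\|\Gamma-I\|+\kappa^2/\theta^2.$$

*Proof.* Exchangeability gives $\psi(0)=\psi(1)$. By the trapezoid formula, $\int_0^1\psi=\psi(0)-\frac12\int_0^1t(1-t)\psi''(t)\,dt$. So the identity holds with $A_\sigma=\Gamma-I+T$, where
$$T=-\frac1{4\lambda}E\Big[DD^T\int_0^1t(1-t)\Lambda_\sigma''(t)\,dt\ \Big|\ W,G\Big].$$

Let $\tilde D$ be a conditionally independent copy of $D$ given $W$. Put $z=D\cdot\tilde D/\sigma^2$, so that $|z|\le\varepsilon^2/\sigma^2\le1$. The Gaussian expectation of $\Lambda_\sigma(t)\tilde\Lambda_\sigma(t')$ is $e^{tt'z}$, and $|\partial_t^2\partial_{t'}^2e^{tt'z}|\le7ez^2$ on $[0,1]^2$. Consequently
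$$E[\|T\|^2\mid W]\le\frac{\varepsilon^4}{\sigma^4}\cdot\frac{E[(D\cdot\tilde D)^2\mid W]}{4\lambda^2}=\frac{\varepsilon^4}{\sigma^4}\|\Gamma\|^2.$$
Finally, $\|\Gamma\|\le\sqrt d+\|\Gamma-I\|$ and $\varepsilon^2\sqrt d/\sigma^2=\kappa^2/\theta^2$. ∎

### 3.3 Removing the noise

If $W$ lies at a sharp corner of $K$, adding noise almost always pushes it out of $K$. The next lemma shows that a slight enlargement of $K$ prevents this.

**Lemma 7.** Let $\kappa\le\theta\le1$ and let $K$ be convex. There is a convex set $K^+$ with
$$\gamma(K^+)\le\gamma(K)+C\theta,\qquad P\big(W\in K,\ u_{K^+,\sigma}(W)<\tfrac12\big)\le C\theta.$$

*Proof.* We may assume that $K\ne\emptyset$. We may also assume that $\theta$ is below a small absolute constant, since otherwise $K^+=\mathbb R^d$ works.

Take $g$ from Lemma 5 with $r=\theta/\sqrt d$, and note that $r\theta=\sigma^2$. Put $f=1-e^{-g}$ and $H=e^{-g}\nabla^2g\succeq0$. Then
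$$\nabla^2f=H-e^{-g}\nabla g\nabla g^T,\qquad |\nabla f|\le1,\qquad x\cdot\nabla f\le2,\qquad -1\le\Delta f\le\operatorname{tr}H.$$

*An energy bound.* For $0<s\le\sigma$ define
$$\mathcal E_s=\frac1{2\lambda}E\Big[\int_0^1D^TH(Y_s+tD)D\,dt\ \Big|\ W\Big]\ge0.$$
By (7) with $V=\nabla f$,
$$E\mathcal E_s\le E[(W+R)\cdot\nabla f(Y_s)]+\frac1{2\lambda}E\int_0^1\big(D\cdot\nabla g(Y_s+tD)\big)^2dt.$$
By Gaussian integration by parts, the first term equals
$$E[Y_s\cdot\nabla f(Y_s)-s^2\Delta f(Y_s)+R\cdot\nabla f(Y_s)]\le4.$$
In the second term, $D\cdot\nabla g(Y_s+tD)$ is monotone in $t$. Its square is therefore at most the sum of its squares at $t=0$ and $t=1$. These have equal expectations by exchangeability, so the second term is at most $2E\|\Gamma\|_{\rm op}\le4$. Thus $E\mathcal E_s\le8$.

*From the energy to the Laplacian.* We have $\varepsilon d^{1/4}\le\sigma$. On the event $|D\cdot G|\le d^{1/4}|D|$, it follows that $\Lambda_s(t)\ge e^{-3/2}$ for $0\le t\le s/\sigma$. Hence $s\le5\sigma\int_0^1\Lambda_s(t)\,dt$ on this event.

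For the complementary event, fix $x$ and a unit vector $e$. Since $g$ is convex and 1-Lipschitz, the integral of $e^THe$ along any line parallel to $e$ is at most $2$. Integrating first over $e\cdot G$ gives
$$s\,E\big[e^TH(x+sG)e\ 1\{|e\cdot G|>d^{1/4}\}\big]\le\exp(-\sqrt d/2).$$
Combining the two cases,
$$s\,E[\langle\Gamma,H(Y_s)\rangle\mid W]\le5\sigma\mathcal E_s+\exp(-\sqrt d/2)\operatorname{tr}\Gamma.$$

*Conclusion.* Outside an event of probability at most $4\kappa^2$, we have $\frac12I\preceq\Gamma\preceq2I$. In that case the heat equation gives
$$E[f(Y_\sigma)\mid W]-f(W)=\int_0^\sigma sE[\Delta f(Y_s)\mid W]\,ds\le10\sigma\int_0^\sigma\mathcal E_s\,ds+4\sigma d\exp(-\sqrt d/2).$$
The last term is at most $Cr$. The term before it has mean at most $80\sigma^2=80r\theta$, so it exceeds $r$ with probability at most $80\theta$.

Thus, outside an event of probability $C\theta$, the condition $W\in K$ implies $E[f(Y_\sigma)\mid W]\le C_1r$ for an absolute constant $C_1$. By Markov's inequality it then implies $u_{K^+,\sigma}(W)\ge\frac12$, where $K^+=\{f\le2C_1r\}$. This set is convex, and it lies in $\{g\le4C_1r\}$ because $r$ is small. Lemma 5 bounds its measure. ∎

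**Lemma 8.** If $\kappa\le\theta\le1$, then $d_c(W,Z)\le9\,d_c(Y_\sigma,Z)+C\theta$.

*Proof.* Put $\delta'=d_c(Y_\sigma,Z)$. Let $K$ be convex and $u=u_{K,\sigma}$. If $1_K(x+\sigma G)\ne1_K(x+\sigma G')$, then one of these values differs from $1_K(x+\sigma G+\sigma G')$. Hence
$$u(x)(1-u(x))\le E|1_K-u|(x+\sigma G).$$
Now $|1_K-u|=1_K+u-2u1_K$. The functions $1_K$, $u$ and $u1_K$ take values in $[0,1]$ and have convex superlevel sets. Lemma 4 therefore gives
$$E[u(1-u)(W)]\le4\delta'+C\theta.\tag{8}$$

If $x\notin K$, then $x+\sigma G$ and $x-\sigma G$ cannot both lie in $K$, so $u(x)\le\frac12$. Thus $1_K\ge u-2u(1-u)$, and (8) gives $P(W\in K)\ge\gamma(K)-9\delta'-C\theta$.

For the upper bound, use $1\{u\ge\frac12\}\le u+2u(1-u)$ with $u=u_{K^+,\sigma}$. Lemma 7 and (8) for $K^+$ give
$$P(W\in K)\le\gamma(K^+)+9\delta'+C\theta\le\gamma(K)+9\delta'+C\theta.\qquad∎$$

### 3.4 Completion of the proof

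Put $\delta=d_c(W,Z)$. Let $L\ge2$ be a constant to be chosen. The constants $C$ below do not depend on $L$, and we may assume $L\kappa\le1$. Fix a convex set $K$ and put
$$K_\sigma=\sqrt{1+\sigma^2}\,K,\qquad v=u_{K_\sigma,\sigma},\qquad p(\sigma)=P(Y_\sigma\in K_\sigma)=Ev(W).$$

*The level $\theta=1$.* By Lemma 6 and Gaussian integration by parts, $Y_\sigma/\sqrt{1+\sigma^2}$ satisfies (2) with the vector $-R/\sqrt{1+\sigma^2}$ and the matrix $A_\sigma/(1+\sigma^2)$. Theorem 3 gives
$$|p(d^{-1/4})-\gamma(K)|\le C\kappa.\tag{9}$$

*The levels $L\kappa\le\theta\le1$.* Mehler's formula gives $\partial_\sigma v=\sigma(1+\sigma^2)^{-1}\mathcal Lv$. Put $s=\sigma/\sqrt2\ge\varepsilon$ and $w=u_{K_\sigma,s}$, so that $v(x)=Ew(x+sG)$. Lemma 6 with $V=\nabla w$ gives
$$E\mathcal Lv(W)=E[R\cdot\nabla w(Y_s)-\langle A_s,\nabla^2w(Y_s)\rangle].$$
By (G3) and Jensen's inequality, $E[\|\nabla^2w(Y_s)\|^2\mid W]\le C\sigma^{-4}v(1-v)(W)$. Conditional Cauchy–Schwarz now yields
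$$|p'(\sigma)|\le C\kappa+\frac C\sigma E\Big[\Big(\|\Gamma-I\|+\frac{\kappa^2}{\theta^2}\Big)\sqrt{v(1-v)}(W)\Big].$$

Since $v$ is log-concave, every superlevel set of $\sqrt{v(1-v)}$ is a difference of two nested convex sets. Also $v(1-v)\le\min(\frac14,|1_{K_\sigma}-v|)$. By Lemma 4,
$$E\sqrt{v(1-v)}(W)\le\delta+C\theta.$$
The same bound holds for $E[v(1-v)(W)]$. Hence
$$|p'(\sigma)|\le C\kappa+\frac C\sigma\Big(\kappa\sqrt{\theta+\delta}+\frac{\kappa^2(\theta+\delta)}{\theta^2}\Big).$$

Integrate this over $L\kappa\le\theta\le1$, using $d\sigma/\sigma=d\theta/\theta$ and $\kappa\log(1/\kappa)\le\sqrt\kappa$. Together with (9), we get at $\theta=L\kappa$
$$|p(\sigma)-\gamma(K)|\le C\big(\kappa+\sqrt{\kappa\delta}+\delta/L^2\big).$$
This holds for every convex $K$, and $d_{TV}(\sqrt{1+\sigma^2}Z,Z)\le C\theta^2$ by (G2). Lemma 8 therefore gives
$$\delta\le CL\kappa+C\sqrt{\kappa\delta}+C\delta/L^2.$$
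Choose $L$ so that the last term is at most $\delta/2$. Then $\delta$ is at most an absolute constant times $\kappa$. ∎

## 4. Proof of Theorem 1

Let $\beta=\beta(r)$ be the double sum in Theorem 1, and let $c_0$ be a small absolute constant. Since $\beta(r)$ is nonincreasing in $r$, we may replace $r$ by $r+\beta(r)/c_0$. If the new $r$ exceeds $c_0$, there is nothing to prove. It thus suffices to show
$$d_c(W,Z)\le Cr\qquad\text{when }r\le c_0\text{ and }\beta\le c_0r.$$

Write $\varphi=\varphi_r$. It is increasing and satisfies $\varphi(x_1+\dots+x_m)\le m^4\sum_l\varphi(x_l)$. For a vector $x$, put $x^-=x1\{|x|\le r\}$ and $x^+=x-x^-$. Then
$$|x^-|^4\le r\varphi(|x|),\qquad |x^+|^2\le\varphi(|x|)/r.\tag{10}$$

### 4.1 Transpositions

An *edge* is a pair $e=\{i,j\}$ inside one stratum $I_k$. Put $q_e=1/n_k$ and $\pi^e=\pi\circ(i\,j)$. Call weights $w_e\ge0$ *admissible* if $\sum_{e\ni i}w_e\le1$ for every $i$. The weights $q_e$ are admissible, and so is the indicator of any matching.

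The spectral gap of random transpositions [6], tensorized over the strata, gives for vector- or matrix-valued $F$
$$E\|F-EF\|^2\le\tfrac12\sum_eq_eE\|F(\pi^e)-F(\pi)\|^2.\tag{11}$$

**Lemma 9.** Suppose $w$ is admissible and $F_e$ depends only on $\pi|_e$. Then $F=\sum_ew_eF_e$ satisfies $E\|F-EF\|^2\le8\sum_ew_eE\|F_e\|^2$.

*Proof.* A transposition $e'$ affects only the terms with $e\cap e'\neq\emptyset$, whose total weight is at most $2$. By Cauchy–Schwarz,
$$E\|F(\pi^{e'})-F(\pi)\|^2\le8\sum_{e:\,e\cap e'\ne\emptyset}w_eE\|F_e\|^2.$$
Insert this in (11) and use $\sum_{e':\,e'\cap e\ne\emptyset}q_{e'}\le2$. ∎

Let $M=\sum_im_{i\pi(i)}$ for any array with zero row and column sums, and let $D_e=M(\pi^e)-M(\pi)$. Direct summation gives $\sum_eq_eD_e=-M$. The symmetry $\pi\leftrightarrow\pi^e$ then gives
$$E[M\cdot V(M)]=\tfrac12\sum_eq_eE[D_e\cdot(V(M+D_e)-V(M))],\qquad \operatorname{Cov}M=\tfrac12\sum_eq_eE[D_eD_e^T].\tag{12}$$

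Put $v_e=\frac12(W(\pi)-W(\pi^e))$. By (12), $\sum_eq_eE[v_ev_e^T]=I/2$. Let $b_i=E\varphi(|a_{i\pi(i)}|)$, so that $\sum_ib_i=\beta$. Since $E\varphi(|v_{\{i,j\}}|)\le C(b_i+b_j)$,
$$\sum_ew_eE\varphi(|v_e|)\le C\beta\qquad\text{for every admissible }w.\tag{13}$$

### 4.2 Extracting a Gaussian component

We first choose a matching. Let $B_e=E[v_e^-(v_e^-)^T]$. Fix a matching with $\lfloor n_k/2\rfloor$ edges in each stratum, and let $\mathcal M$ be its image under a uniform stratified permutation. The weights $P(e\in\mathcal M)$ are admissible and at least $q_e$.

By (10) and (13), the mean of $\sum_{e\in\mathcal M}B_e$ is at least $(\frac12-C\beta/r)I$. By Lemma 9, its mean square deviation is at most $Cr\beta$. If $c_0$ is small enough, we can therefore fix a deterministic matching $\mathcal M$ with
$$B:=\sum_{e\in\mathcal M}B_e\succeq I/4.$$

Let $i'$ be the partner of $i$ in $\mathcal M$, with $i'=i$ if $i$ is unmatched. From now on,
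$$M=W-\sum_{e\in\mathcal M}v_e=\sum_im_{i\pi(i)},\qquad m_{ij}=\tfrac12(a_{ij}+a_{i'j}).$$
The array $m$ has zero row and column sums. Its increments $D_e$ also satisfy (13), because $E\varphi(|D_{\{i,j\}}|)\le C(b_i+b_{i'}+b_j+b_{j'})$.

Take independent uniform signs $\eta_e$ for $e\in\mathcal M$, independent of $\pi$. Composing $\pi$ with the transpositions $e$ for which $\eta_e=-1$ preserves its law. Hence
$$W\overset{d}=M+S^++S^-,\qquad S^\pm=\sum_{e\in\mathcal M}\eta_ev_e^\pm.$$
The three summands are uncorrelated. With $B'=\operatorname{Cov}S^+$, we get $\operatorname{Cov}M=I-B-B'$.

Given $\pi$, the sums $S^+$ and $S^-$ use disjoint sets of signs, so they are independent. Let $\Sigma^-=\sum_{e\in\mathcal M}v_e^-(v_e^-)^T$. The convex distance between the conditional law of $S^-$ and $N(0,B)$ is at most
$$C\Big(\sum_{e\in\mathcal M}|v_e^-|^4\Big)^{1/2}+C\|\Sigma^--B\|.$$
Indeed, this is trivial if $\|\Sigma^--B\|>1/8$. Otherwise $\Sigma^-\succeq I/8$, and it follows from (G2) and Theorem Z applied to the vectors $(\Sigma^-)^{-1/2}v_e^-$.

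By (10), (13) and Lemma 9, the expectation of this bound is at most $C\sqrt{r\beta}$. Thus
$$d_c\big(W,\ M+S^++B^{1/2}G\big)\le Cr.\tag{14}$$

### 4.3 Decoupling the large increments

**Lemma 10.** Let $X=M+\sqrt t\,S^+$ with $0\le t\le1$, and let $w$ be admissible. Let $\xi_e=v_e^+$ for all $e$, or $\xi_e=D_e^+$ for all $e$. Let $\zeta_e$ be random vectors with $|\zeta_e|\le2|\xi_e|$. If $\|H(x)-H(y)\|_{\rm op}\le C\min(1,|x-y|)$, then
$$\Big|\sum_ew_eE\langle\xi_e\xi_e^T,\ H(X+\zeta_e)-EH(X)\rangle\Big|\le C\beta.$$

*Proof.* We use a coupling in the style of [3]. Fix $e=\{i,j\}\subset I_k$. Independently of each other and of everything else, choose $J_1$ uniformly in $I_k$ and $J_2$ uniformly in $I_k\setminus\{i\}$. Put $\tau=(i\,J_1)(j\,J_2)$ and $\pi^*=\pi\tau^{-1}$.

Then $\pi^*$ is uniform and independent of $(J_1,J_2)$. Moreover, $(\tau(i),\tau(j))$ is a uniform ordered pair of distinct elements of $I_k$. Since $\pi=\pi^*\tau$, it follows that $\pi|_e$ is independent of $\pi^*$.

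Let $X^*$ be $X$ computed from $\pi^*$ with the same signs. It has the law of $X$ and is independent of $\xi_e$. So we may replace $EH(X)$ by $H(X^*)$ in the term for $e$. The absolute value of that expectation is then at most
$$CE\big[|\xi_e|^2\min(1,\,2|\xi_e|+|X-X^*|)\big]\le CE\varphi\big(2|\xi_e|+|X-X^*|\big).$$
Here we used that $|\xi_e|>r$ whenever $\xi_e\ne0$, and that $\varphi(x)=x^2\min(1,x)$ for $x>r$.

Put $N_l(\pi)=\sum_{x,y\in\{l,l'\}}|a_{x\pi(y)}|$ and $\alpha_l=E\varphi(N_l(\pi))$, so that $\sum_l\alpha_l\le C\beta$. The block $\{l,l'\}$ contributes a vector of norm at most $N_l(\pi)$ to $X$. Since $\pi$ and $\pi^*$ agree outside $\{i,j,J_1,J_2\}$,
$$|X-X^*|\le\sum_{l\in\{i,j,J_1,J_2\}}\big(N_l(\pi)+N_l(\pi^*)\big).$$
Each of $\pi$ and $\pi^*$ is independent of $(J_1,J_2)$. Hence
$$E\varphi(|X-X^*|)\le C\Big(\alpha_i+\alpha_j+\frac1{n_k}\sum_{l\in I_k}\alpha_l\Big).$$
Multiply by $w_e$ and sum, using (13) and $\sum_{e\subset I_k}w_e\le n_k/2$. ∎

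### 4.4 Two interpolations

Fix a convex set $K$. For $\Sigma\succeq I/4$ put $f_\Sigma(x)=P(x+\Sigma^{1/2}G\in K)$. Differentiating the Gaussian density, as in (G3), shows that $\|\nabla^2f_\Sigma\|\le C$. It also shows that all derivatives of $f_\Sigma$ of order at most four along unit vectors are bounded by $C$. In particular, the Hessians below satisfy the hypothesis of Lemma 10.

*Replacing $S^+$.* Let $X_t=M+\sqrt t\,S^+$, $f_t=f_{B+(1-t)B'}$ and $H=\nabla^2f_t$. Let $U$ be an independent uniform variable on $[-1,1]$. Averaging over each sign $\eta_e$ gives
$$\frac d{dt}Ef_t(X_t)=\frac12\sum_{e\in\mathcal M}E\big\langle v_e^+(v_e^+)^T,\ H(X_t+\sqrt t(U-\eta_e)v_e^+)-EH(X_t)\big\rangle.$$
By Lemma 10,
$$|Ef_B(M+S^+)-Ef_{B+B'}(M)|\le C\beta.\tag{15}$$

*Replacing $M$.* Now let $f_t=f_{I-t\operatorname{Cov}M}$ and $H(x)=\nabla^2f_t(\sqrt t\,x)$, and let $U$ be uniform on $[0,1]$. By (12),
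$$\frac d{dt}Ef_t(\sqrt t\,M)=\frac14\sum_eq_eE\big\langle D_eD_e^T,\ H(M+UD_e)-EH(M)\big\rangle.$$
By Lemma 10, the events $|D_e|>r$ contribute at most $C\beta$ in absolute value.

On the event $|D_e|\le r$, apply the trapezoid rule in $U$, with error at most $C|D_e^-|^4$. The two endpoints contribute equally, by the symmetry $\pi\leftrightarrow\pi^e$. Up to an error $Cr\beta$, these events therefore contribute
$$\tfrac14E\langle F-EF,H(M)\rangle,\qquad F=\sum_eq_eD_e^-(D_e^-)^T.$$
By Lemma 9, this is at most $C\sqrt{r\beta}$ in absolute value. Integrating over $t\in[0,1]$ gives
$$|Ef_{B+B'}(M)-\gamma(K)|\le Cr.\tag{16}$$

Inequalities (14), (15) and (16) prove Theorem 1. ∎

## 5. Randomized experiments and sharpness

### 5.1 Stratified sampling and experiments

Independently in each stratum $I_k$, select a uniformly random subset of size $p_kn_k$. Let $x_i\in\mathbb R^d$ be centered within strata. Let $T$ be the sum of the selected $x_i$, and assume that $\Sigma=\operatorname{Cov}T$ is invertible. Stratified sample means, and stratified differences in means of outcomes and covariates, have this form after centering.

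**Corollary 11.** Put $\mu_s=\sum_kp_k(1-p_k)\sum_{i\in I_k}|\Sigma^{-1/2}x_i|^s$. Then
$$d_c(\Sigma^{-1/2}T,Z)\le C\min(\mu_3,\sqrt{\mu_4}).$$

*Proof.* Fix $J_k\subset I_k$ of size $p_kn_k$ and take $a_{ij}=(1\{j\in J_k\}-p_k)\Sigma^{-1/2}x_i$. Then $\beta_s\le\mu_s$ for $s=3,4$, and (1) applies. ∎

For one stratum, let $\tilde x_i$ be the population standardized by its covariance matrix. The bound becomes
$$\frac C{\sqrt{np(1-p)}}\min\Big\{\frac1n\sum_i|\tilde x_i|^3,\ \Big(\frac1n\sum_i|\tilde x_i|^4\Big)^{1/2}\Big\}.$$
Suppose that $p$ is bounded away from $0$ and $1$ and that the coordinates of $\tilde x_i$ have bounded fourth moments. Then this bound is $O(d/\sqrt n)$. The bound of Wang and Li [18], which underlies their theory of rerandomization, is $O((d^{7/4}/\sqrt n)^{1/3})$ in this setting.

### 5.2 The threshold $d=\sqrt n$ is sharp

Take $d\ge2$ and one stratum of size $n=2dm$, where $m$ is a sufficiently large multiple of $5$. Let $p=1/5$. Fix $d$ disjoint groups of $m$ units, and let $X_j$ be the standardized number of selected units in group $j$. Then $\frac12I\preceq\operatorname{Cov}X\preceq2I$. The standardized group-indicator vectors have norm $O(\sqrt d)$, so Corollary 11 gives the bound $Cd/\sqrt n$.

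Let $Y\sim N(0,\operatorname{Cov}X)$ and consider the convex function
$$Q(x)=\sum_j(x_j^4+x_j^3+x_j^2).$$
The hypergeometric variable $X_j$ has skewness at least $c/\sqrt m$ and excess kurtosis $O(1/m)$. Hence $EQ(X)-EQ(Y)\ge cd/\sqrt m$.

A transposition changes at most two coordinates of $X$, each by $O(m^{-1/2})$, and $EX_j^6\le C$. So (11) gives $\operatorname{Var}Q(X)\le Cn/m\le Cd$. The Gaussian Poincaré inequality gives $\operatorname{Var}Q(Y)\le Cd$.

Apply Chebyshev's inequality to the sublevel set of $Q$ at the midpoint of the two means. This yields
$$d_c(X,Y)\ge1-Cn/d^2.$$
For these populations, the distance therefore tends to $0$ if $d/\sqrt n\to0$ and to $1$ if $d/\sqrt n\to\infty$.

### 5.3 The bounds are attained

Zhilova [19, Theorem 1.4] constructs, in every dimension, sums of bounded i.i.d. vectors that attain the third-moment rate, and others that attain the fourth-moment rate. These lower bounds transfer to Theorem 1, because independent sums are limits of stratified statistics.

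To see this, let $x_1,\dots,x_m$ be a centered list. The stratum $a_{ij}=(1\{i=1\}-1/m)x_j$ contributes the uniform element $x_{\pi(1)}$ to $W$. It contributes at most twice the $s$th moment of that element to $\beta_s$. Any bounded centered law can be approximated by such lists. So neither bound in (1) can be improved by a factor that tends to zero with $d$.

One of her examples has isotropic summands with $|X_i|=\sqrt d$ and
$$d_c\Big(n^{-1/2}\sum_iX_i,\ Z\Big)\ge c\min(1,d/\sqrt n).$$
Resampling one summand gives an exchangeable pair with $R=0$, $E\|\Gamma-I\|^2\le d^2/n$ and $\varepsilon=2\sqrt{d/n}$. Thus the bound of Theorem 2, taken as a whole, is also attained up to a constant for all $d\le\sqrt n$.
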